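# Ginzburg-Landau model with weak random pinning domains: zero linear resistivity and infinite tilt modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the magnetic Ginzburg-Landau energy of a large two-dimensional sample containing small pinning domains of random strength. The Ginzburg-Landau parameter is fixed and arbitrary, the applied field takes any value below the second critical field, and the impurities may be arbitrarily weak. We prove that they destroy flux flow. If a small current $J$ is applied to a ground state, the mean electric field is $o(|J|)$ on all time scales $1\ll T\ll |J|^{-2}$, uniformly in the size of the sample. At $T=1/|J|$ it is $O(|J|^{1+\beta})$ for some $\beta>0$. In particular the linear resistivity is zero. For columnar impurities in three dimensions, we prove that the tilt modulus is infinite. Both statements fail without impurities. The proofs need no information on the arrangement of the vortices. They rest on the fact that two nearby states of low energy differ essentially only on a sparse set.

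**Contents.** 1. Introduction and main results. 2. Main tools. 3. A model problem: the homogeneous plane. 4. Nearby states of low energy differ on a sparse set. 5. Proofs of Theorems 1 and 2. A. Proof of Lemma 2. B. Proof of Lemma 3.

## 1 Introduction and main results

This paper concerns the states of low energy of the functional

$$
G(u,A)=\frac12\int_{\mathbb T_L}\Big\{|\nabla_Au|^2+(h-H)^2+\frac{\kappa^2}{2}(a^2-|u|^2)^2\Big\},\qquad \nabla_A=\nabla-iA,\quad h=\operatorname{curl}A, \tag{1}
$$

on the torus $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$, where the integer $L$ tends to infinity. The Ginzburg-Landau parameter $\kappa>0$ and the applied field $H\in[0,\kappa^2)$ are fixed; in these units $\kappa^2$ is the second critical field. The flux is not prescribed: $u$ is a section of a Hermitian line bundle of arbitrary degree, and $A$ is a connection on it.

To describe the pinning term $a$, take a measurable set $\omega\subset[0,1)^2$ of positive area and $\delta>0$ with $1/\delta\in\mathbb N$. Divide $\mathbb T_L$ into the *cells* $\delta(k+[0,1)^2)$, and choose a set $K$ of indices $k$. The corresponding cells are called *occupied*.

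**Definition.** The *pinning domains* are the sets $\omega_\delta^k=\delta(k+\omega)$, $k\in K$. Given *contrasts* $\xi_k\in[0,1]$, we put $a^2=1-\xi_k$ in $\omega^k_\delta$, and $a=1$ outside the pinning domains.

Fix two lengths $0<r_0<D$. With a constant $\gamma=\gamma(\kappa,H,r_0,D)>0$ given by Proposition 4, we assume:

- **(H1)** Every disc of radius $D$ contains a disc of radius $r_0$ which meets only occupied cells.
- **(H2)** $\delta\le\gamma|\omega|$, and $|\omega|\,\xi_k\le\gamma$ for all $k$.
- **(H3)** The $\xi_k$ are independent, with a common density $p\in W^{1,1}(\mathbb R)$ such that $I:=\int (p')^2/p<\infty$.

For example, all cells may be occupied, and $p$ may be proportional to $x^2(\sigma-x)^2$ on $[0,\sigma]$, with $\sigma$ as small as we like. The impurities may also form small clusters at large mutual distances. When $|\omega|\le\gamma$, contrasts of order one are allowed.

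The practical purpose of impurities is to suppress dissipation. A current exerts a force on the vortices. In a homogeneous sample they drift and induce an electric field proportional to the current [3], so that the mixed state is an ordinary resistor. Larkin [14] and Larkin and Ovchinnikov [15] predicted that any amount of disorder stops this flux flow, even when no single impurity can hold a vortex. For columnar defects, Nelson and Vinokur [19] predicted a phase, the Bose glass, in which the vortex lines have no linear response to a tilt of the applied field.

The mathematical theory of pinning grew out of the vortex analysis of [5, 21], and deals mainly with the limit $\kappa\to\infty$ in a fixed sample. Lassoued and Mironescu [16] treated one inclusion. Dos Santos and Misiats [8], whose model is our starting point, proved that finitely many shrinking inclusions capture the vortices of minimizers although $a\to1$ almost everywhere. Oscillating pinning terms with a magnetic field were studied in [1, 7]; see [20] for recent three-dimensional results. Dos Santos, Rodiac and Sandier [9] showed that a periodic or random term oscillating faster than the coherence length acts, as $\kappa\to\infty$, like its mean value.

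The closest dynamical results are those of Serfaty and Tice [22], for finitely many vortices, and of Duerinckx and Serfaty [10], in the mean-field regime. Both derive motion laws with pinning and current as $\kappa\to\infty$. The effect of small-scale disorder on many interacting vortices is described in [10] as largely open. To our knowledge, neither the vanishing of the resistivity nor the divergence of the tilt modulus had been proved for the Ginzburg-Landau model with weak disorder.

Two obstacles arise at fixed $\kappa$. There is no reduction to point vortices, and the ground state is not known. Moreover, pinning by weak impurities is a collective effect, which is invisible in any bounded region. We therefore argue by contradiction. If the vortices could slide, then in two dimensions one could slide many parts of the sample independently, at almost no cost. The ground state energy would then be too singular a function of the contrasts.

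**Notation.**

- We write $\Psi=(u,A)$, $(z,z')=\operatorname{Re}(\bar zz')$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The mean of $f$ over $\mathbb T_L$ is $\langle f\rangle$.
- The *excess* of $\Psi$ is $\mathcal E(\Psi)=G(\Psi)-\min G$.
- A statement holds *with high probability* if its probability is at least $1-\exp(-cL^2)$ for $L\ge L_0$. Here $c>0$ and $L_0$ may depend on the parameters fixed before the statement.

A *path* is a family $\Psi_t$, $0\le t\le T$, on a fixed bundle, with $|u_t|\le1$ and $\Psi_t-\Psi_0\in H^1(0,T;L^2)$. Its electric field is $E=-\partial_tA$. The time-dependent Ginzburg-Landau equations with imposed mean current $J\in\mathbb R^2$ read, in the temporal gauge,

$$
\partial_tu=\nabla_A^2u+\kappa^2(a^2-|u|^2)u,\qquad E+(iu,\nabla_Au)=J-\nabla^\perp h. \tag{2}
$$

By a *solution* we mean a path which solves (2) weakly and satisfies the usual energy inequality

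$$
G(\Psi_t)+\int_0^t\!\!\int_{\mathbb T_L}|\partial_t\Psi|^2\le G(\Psi_0)+\int_0^t\!\!\int_{\mathbb T_L}J\cdot E,\qquad 0\le t\le T. \tag{3}
$$

Set $\overline E=\frac1T\int_0^T\langle E\rangle\,dt$.

**Theorem 1.** *Assume (H1)–(H3). There are $\beta>0$ and $C$, depending only on $\kappa,H,r_0,D,\delta,|\omega|$ and $I$, with the following property. Let $J\neq0$ and $1\le T\le|J|^{-2}$. With high probability, every solution with $\mathcal E(\Psi_0)\le|J|^2TL^2$, and in particular every solution starting from a minimizer, satisfies*

$$
|\overline E|\le C|J|\Big(\frac1T+|J|^2T\Big)^{\beta}. \tag{4}
$$

For $T=1/|J|$ this is the non-Ohmic law $|\overline E|\le C|J|^{1+\beta}$. The linear resistivity of the ground state is the limit of $|\overline E|/|J|$ as $L\to\infty$, then $J\to0$, then $T\to\infty$. By (4), it is zero.

Next, regard the pinning domains as cross-sections of columns in $\mathbb T_L\times(\mathbb R/T\mathbb Z)$, so that $a$ does not depend on $x_3$. Apply the tilted field $(H_\perp,H)$, with $H_\perp\in\mathbb R^2$, and minimize over all line bundles the energy

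$$
G^{3D}(u,A)=\frac12\int\Big\{|\nabla_Au|^2+|\operatorname{curl}A-(H_\perp,H)|^2+\frac{\kappa^2}2(a^2-|u|^2)^2\Big\}.
$$

Let $\overline h_\perp$ be the mean of the horizontal part of $\operatorname{curl}A$.

**Theorem 2.** *Assume (H1)–(H3), and let $0<|H_\perp|\le1$. With high probability, for every height $T\ge1/|H_\perp|$, every minimizer of $G^{3D}$ satisfies*

$$
|\overline h_\perp|\le C|H_\perp|^{1+2\beta},
$$

*with $\beta$ and $C$ as in Theorem 1. Thus the transverse permeability is zero; equivalently, the tilt modulus is infinite.*

**Remark 1.** If $\kappa/\sqrt2<H<\kappa^2$, minimizers have a positive density of vortices. For $a\equiv1$ one then has $|\overline E|\ge c|J|$ and $|\overline h_\perp|\ge c|H_\perp|$ (Proposition 6). Both theorems therefore describe a discontinuity at zero disorder.

**Remark 2.** The physical theories predict more: a positive critical current, and $\overline h_\perp=0$ for small $H_\perp$. We prove neither of these, and we say nothing about times beyond $|J|^{-2}$. Our exponent $\beta$ is small, and it deteriorates as the disorder becomes weaker.

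**Remark 3.** Playing slow deformations against the dependence of the energy on the disorder is an idea of Aizenman and Wehr [2], made quantitative for spin systems by Dario, Harel and Peled [6]. In those works the deformation comes from a continuous symmetry. Here it is the unknown difference of two states.

## 2 Main tools

This section contains:

- a local version of the excess,
- elliptic estimates for pairs of almost minimizers,
- a bound on the set of approximate slopes of the ground state energy.

### 2.1 Local excess

A *configuration* is a pair $\Psi=(u,A)$ such that, in local trivializations, $u\in H^1\cap L^\infty$, $A\in L^2$ and $\operatorname{curl}A\in L^2$. Gauge functions belong to $H^1$. We call $\Psi$ *admissible* if $|u|\le1$. Since $a\le1$, truncating $|u|$ at $1$ does not increase $G$. The minimum of $G$ is attained, because only finitely many degrees compete, and minimizers are admissible.

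A *modification* of $\Psi$ in an open disc $O$ is a configuration, possibly on another bundle, which coincides with $\Psi$ outside a compact subset of $O$. Let $\mathcal E(\Psi,O)$ be the supremum of $G(\Psi)-G(\tilde\Psi)$ over these modifications $\tilde\Psi$. Modifications in disjoint discs can be made simultaneously. Hence

$$
\sum_i\mathcal E(\Psi,O_i)\le\mathcal E(\Psi)\qquad\text{for disjoint discs }O_i. \tag{5}
$$

We change the bundle only through the following operation.

**(R)** *If $u=0$ in a disc $B$, then $h$ can be replaced in $B$ by any constant $c$ with $c|B|-\int_Bh\in2\pi\mathbb Z$, without any change outside $B$.*

Indeed, let $B=B(0,r)$. Adding to $A$ a field with zero tangential trace makes $h$ constant in $B$. Adding further $n(r^{-2}-|x|^{-2})x^\perp$ in $B$, with $n\in\mathbb Z$, raises this constant by $2\pi n/|B|$. The singular term is a pure gauge on $B\setminus\{0\}$, and it is absorbed by a change of bundle.

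### 2.2 Adapted pairs

Let $\Psi,\Psi'$ be admissible configurations on the same bundle, and write

$$
\Phi=\Psi'-\Psi=(v,\alpha),\qquad \mathcal E(O)=\mathcal E(\Psi,O)+\mathcal E(\Psi',O).
$$

The pair is *adapted* if

$$
\operatorname{div}\alpha=(iu,v). \tag{6}
$$

A gauge transformation applied to both configurations preserves (6) and $|\Phi|$.

**Lemma 1.** *Any such pair becomes adapted after a gauge transformation of $\Psi'$ which preserves $\langle\alpha\rangle$ and does not increase $\langle|\Phi|^2\rangle$.*

*Proof.* Minimize $\int|u'e^{-i\chi}-u|^2+|A'-\nabla\chi-A|^2$ over $\chi\in H^1(\mathbb T_L,\mathbb R)$. We may assume $\langle\chi\rangle\in[0,2\pi]$, so a minimizer exists. Its Euler-Lagrange equation is (6), and $\langle\nabla\chi\rangle=0$. ∎

**Lemma 2.** *Let $0\le a\le1$ be measurable, and let $\Psi$ be admissible with $\mathcal E(\Psi,B(y,4))\le1$.*

1. *The energy of $\Psi$ in $B(y,3)$ is at most $C(\kappa,H)$. In particular, in some gauge,*
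$$
\operatorname{div}A=0\ \text{ in }B(y,3),\qquad\|\Psi\|_{H^1(B(y,3))}\le C. \tag{7}
$$
2. *In any gauge satisfying (7), $\|G'(\Psi)\|_{H^{-1}(B(y,2))}\le C\,\mathcal E(\Psi,B(y,4))^{1/2}$.*
3. *Let $(\Psi,\Psi')$ be adapted, with $\mathcal E_y:=\mathcal E(B(y,4))\le1$ and $\|\Phi\|_{L^2(B(y,3))}\le1$. In any gauge satisfying (7),*
$$
\|G'(\Psi')\|_{H^{-1}(B(y,2))}\le C\mathcal E_y^{1/2},\qquad \|\Phi\|_{H^1(B(y,1))}\le C\big(\|\Phi\|_{L^2(B(y,3))}+\mathcal E_y^{1/2}\big).
$$

*The constants in 2 and 3 depend only on $\kappa$, $H$ and the bound in (7).*

The proof is in Appendix A.

### 2.3 The ground state energy as a function of the contrasts

Let $\rho_k(u)$ be the mean of $|u|^2$ over $\omega^k_\delta$, and let $\rho(u)=(\rho_k(u))_{k\in K}$. Denote by $G_0$ the functional (1) with $a\equiv1$, and put $w=\kappa^2\delta^2|\omega|/2$. Up to a term independent of $\Psi$, we have $G=G_0+w\,\xi\cdot\rho(u)$. For $\xi\in\mathbb R^K$ define the Lipschitz function

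$$
F(\xi)=\inf\{G_0(\Psi)/w+\xi\cdot\rho(u)\;:\;\Psi\text{ admissible}\}.
$$

If $\xi$ is the actual vector of contrasts and $\Psi$ is admissible, then

$$
F(\xi+\xi')\le F(\xi)+\mathcal E(\Psi)/w+\xi'\cdot\rho(u)\qquad\text{for all }\xi'\in\mathbb R^K. \tag{8}
$$

So each state of small excess provides an approximate slope of $F$ at $\xi$. The next lemma says that there are usually few such slopes.

**Lemma 3.** *Let $\mathbf e_1,\dots,\mathbf e_M\in\mathbb R^K$ be deterministic unit vectors with disjoint supports, and let $\sigma>0$. Consider the convex set*

$$
S(\xi)=\Big\{y\in[-8,8]^M:\ F\Big(\xi+\sum_it_i\mathbf e_i\Big)\le F(\xi)+M\sigma^2+t\cdot y\ \text{ for all }t\in\mathbb R^M\Big\}.
$$

*Then, for every $\ell>0$,*

$$
\mathbb P\big(|\xi\cdot\mathbf e_i|\le8\text{ for all }i,\ \text{ and }\ |S(\xi)|\ge\ell^M\big)\le\big(192\sqrt I\,\sigma/\ell\big)^M. \tag{9}
$$

The proof is in Appendix B.

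## 3 A model problem: the homogeneous plane

The disorder sees a configuration only through the numbers $\rho_k(u)$. We show here that these numbers detect every small displacement of an almost minimizer. The argument is deterministic and has three steps.

- Almost minimizers converge locally to stable solutions of the homogeneous equations (Proposition 1).
- These solutions have isolated zeros (Proposition 2), and no bounded infinitesimal deformation preserving $|u|$ (Proposition 3).
- A compactness argument transfers this rigidity to the pinned model (Proposition 4).

We use logarithmic cut-off functions, as in [4]. If $f\ge0$ has uniformly bounded integrals over the unit discs of $\mathbb R^2$, there are $\zeta_R\in C_c^\infty(B(0,R^2),[0,1])$, equal to $1$ in $B(0,R)$, with

$$
\int|\nabla\zeta_R|^2f\le C/\ln R. \tag{10}
$$

### 3.1 Limits of almost minimizers

**Proposition 1.** *Let $\Psi_n$ be admissible configurations on $\mathbb T_{L_n}$, with measurable pinning terms $0\le a_n\le1$. Suppose that $R_n\to\infty$, $L_n>2R_n$, $a_n\to1$ in $L^1_{\rm loc}(\mathbb R^2)$ and $\mathcal E(\Psi_n,B(0,R_n))\to0$. Then, along a subsequence and in suitable gauges with $\operatorname{div}A_n=0$, we have $\Psi_n\to\Psi=(u,A)$ in $H^1_{\rm loc}(\mathbb R^2)$. Moreover:*

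1. *$\Psi$ is real analytic, $|u|\le1$, and*
$$
-\nabla_A^2u=\kappa^2(1-|u|^2)u,\qquad-\nabla^\perp h=(iu,\nabla_Au). \tag{11}
$$
2. *For every compactly supported $\phi\in H^1(\mathbb R^2,\mathbb C)$,*
$$
\mathcal H(\phi):=\int|\nabla_A\phi|^2-\kappa^2(1-|u|^2)|\phi|^2+2\kappa^2(u,\phi)^2\ge0. \tag{12}
$$
3. *$\inf_y\int_{B(y,1)}|u|^2>0$.*

*Proof.* **Step 1: Convergence.** By Lemma 2, $h_n$ is bounded in $L^2(B(y,1))$, uniformly for $|y|\le R_n-4$. In complex notation, define

$$
A_n(z)=\frac i{2\pi}\int_{B(0,R_n-4)}h_n(y)\Big[\frac1{\bar z-\bar y}+\mathbf 1_{|y|>1}\Big(\frac1{\bar y}+\frac{\bar z}{\bar y^2}\Big)\Big]dy .
$$

This field has divergence $0$ and curl $h_n$ in $B(0,R_n-4)$, so it defines a gauge there. For large $y$ the bracket is $O(|z|^2|y|^{-3})$. Together with the $L^2$ estimate for the Cauchy transform, this shows that $A_n$ is bounded in $H^1_{\rm loc}$. Hence so is $u_n$.

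By Lemma 2, $\Delta\Psi_n$ is the sum of a term bounded in $L^{3/2}_{\rm loc}$ and a term tending to $0$ in $H^{-1}_{\rm loc}$; see (22). A subsequence therefore converges in $H^1_{\rm loc}$ to a solution of (11) with $\operatorname{div}A=0$. It is smooth by elliptic regularity. Smooth solutions of a system $-\Delta Y=f(x,Y,\nabla Y)$ with $f$ analytic are analytic [18], which gives 1. In the limit, no smooth compactly supported perturbation lowers the energy. This gives 2.

**Step 2: $u\not\equiv0$.** Suppose that $u\equiv0$. Then $h$ is constant by (11). Fix a disc $B$. Since $u_n\to0$ in $H^1_{\rm loc}$, we can cut off $u_n$ so that it vanishes in $B$, at a cost $o(1)$. We then use (R) to add or remove one flux quantum. In the limit we obtain

$$
\pm2\pi(h-H)+2\pi^2/|B|\ge0 .
$$

As $B$ is arbitrary, $h=H$. The bottom of the spectrum of $-\nabla_A^2$ on $\mathbb R^2$ is then $H<\kappa^2$, which contradicts (12).

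**Step 3: Proof of 3.** Suppose that $\int_{B(y_j,1)}|u|^2\to0$. If $n_j$ grows fast enough, the translates $\Psi_{n_j}(\cdot+y_j)$ satisfy the assumptions of the proposition, and the order parameter of their limit vanishes in $B(0,1)$. Being analytic, it vanishes identically. This contradicts Step 2. ∎

### 3.2 The zeros of the limit

For minimizers in bounded domains, a result of the following type is due to Elliott, Matano and Tang [11].

**Proposition 2.** *In Proposition 1, the zeros of $u$ are isolated.*

*Proof.* We first show that $U=\{u\ne0\}$ is connected. Let $U_1$ be a component of $U$, and let $u_1=u\mathbf 1_{U_1}$. This function is locally Lipschitz, and $(u,iu_1)=0$. Testing the first equation in (11) with $\zeta_R^2u_1$ gives

$$
\mathcal H(i\zeta_Ru_1)=\int|\nabla\zeta_R|^2|u_1|^2,
$$

which tends to $0$ by (10). Apply the Cauchy-Schwarz inequality for the nonnegative form $\mathcal H$ to $i\zeta_Ru_1$ and a fixed test function. Letting $R\to\infty$, we find that $-\nabla_A^2u_1=\kappa^2(1-|u|^2)u_1$ weakly in $\mathbb R^2$. So $u_1$ is analytic, and it cannot vanish on another component of $U$. Thus $U=U_1$.

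The zero set of a nonzero analytic function on $\mathbb R^2$ is a locally finite graph in which every vertex has even degree, possibly zero [23]. Apply this to $|u|^2$. If the graph had an edge, we could prolong that edge in both directions. We would obtain either a simple closed curve or a simple curve going to infinity at both ends. By Jordan's theorem, such a curve would disconnect the dense set $U$. ∎

### 3.3 A Liouville theorem

**Proposition 3.** *Let $\Psi$ be as in Proposition 1. Let $Y=(v,\alpha)$ be smooth, with $\sup_y\|Y\|_{L^2(B(y,1))}<\infty$, and suppose that*

$$
(u,v)=0,\qquad\operatorname{div}\alpha=(iu,v),\qquad-\nabla^\perp\operatorname{curl}\alpha=(iv,\nabla u)+(iu,\nabla v)-|u|^2\alpha . \tag{13}
$$

*Then $Y=0$.*

*Proof.* In $U$ we can write $v=i\psi u$ with $\psi$ real. Put $q=\nabla\psi-\alpha$. The last equation in (13) becomes $-\nabla^\perp\operatorname{curl}\alpha=|u|^2q$. For $\zeta\in C^\infty_c(U)$, test it with $\nabla(\zeta^2\psi)-\zeta^2\alpha$:

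$$
\int\zeta^2\big(|u|^2|q|^2+(\operatorname{curl}\alpha)^2\big)=-2\int\zeta\big(|u|^2\psi\,q\cdot\nabla\zeta+(\operatorname{curl}\alpha)\,\nabla\zeta\times\alpha\big).
$$

Since $|u||\psi|=|v|$, it follows that

$$
\int\zeta^2\big(|u|^2|q|^2+(\operatorname{curl}\alpha)^2\big)\le4\int|\nabla\zeta|^2|Y|^2 .
$$

The zeros of $u$ are isolated, points have zero capacity, and $Y$ is locally bounded. So this inequality extends to $\zeta=\zeta_R$. By (10), $q=0$ in $U$ and $\operatorname{curl}\alpha=0$.

Since $U$ is connected, $\psi$ extends to a smooth function on $\mathbb R^2$ with $\nabla\psi=\alpha$. By (13), $\Delta\psi=|u|^2\psi$. The Poincaré inequality and assertion 3 of Proposition 1 give

$$
\|\psi\|_{L^2(B(y,1))}\le C\big(\|\nabla\psi\|_{L^2(B(y,1))}+\|u\psi\|_{L^2(B(y,1))}\big)\le C,
$$

uniformly in $y$. Testing with $\zeta_R^2\psi$, we find

$$
\int\zeta_R^2\big(|\nabla\psi|^2+|u|^2\psi^2\big)\le4\int|\nabla\zeta_R|^2\psi^2\longrightarrow0 .
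$$

Hence $Y=0$. ∎

### 3.4 The pinning domains detect small displacements

For an adapted pair and a square $Q$, set

$$
\mu(Q)=\Big(\frac1{|Q|}\int_Q|\Phi|^2\Big)^{1/2},\qquad\Delta_k=\rho_k(u')-\rho_k(u).
$$

A *site* is the center $y$ of a unit square of the integer grid, and $\mu(y)$ is the value of $\mu$ on that square. The next result is in the spirit of the determining volume elements of Foias and Titi [12], except that only the modulus of $u$ is observed.

**Proposition 4.** *There are $\gamma>0$ and $R_0\ge1$, depending only on $\kappa,H,r_0,D$, with the following property. Assume (H1), (H2) and $L>2R_0$. Let $(\Psi,\Psi')$ be adapted, and let $y$ be a site such that*

$$
\mu(z)\le\exp(|z-y|/R_0)\,\mu(y)\quad\text{for all sites }z\text{ with }|z-y|\le R_0, \tag{14}
$$

*and such that $\mu(y)\le1/R_0$ and $\mathcal E(B(y,R_0))\le\mu(y)^2/R_0^2$. Then*

$$
\mu(y)\le R_0\,\delta^2\sum_{\omega^k_\delta\subset B(y,R_0)}|\Delta_k|. \tag{15}
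$$

*Proof.* Otherwise there is, for each $n$, a counterexample with $R_0=n$ and $\gamma=1/n$. All its data, including $\delta_n$ and $\omega_n$, may depend on $n$. Place the origin at $y$, and let $\mu_n=\mu(0)\in(0,1/n]$. By (H2), $a_n\to1$ in $L^1_{\rm loc}$. So Proposition 1 applies to $\Psi_n$, and we use the gauges it provides.

**Step 1: Linearization.** By (14) and Lemma 2, $Y_n=\Phi_n/\mu_n$ is bounded in $H^1_{\rm loc}$. In particular $\Psi_n'\to\Psi$ in $H^1_{\rm loc}$. Along a subsequence, $Y_n\to Y=(v,\alpha)$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The $L^2$ norm of $Y$ is $1$ on the unit square at the origin, and at most $1$ on all the others.

Lemma 2 also gives $(G'(\Psi'_n)-G'(\Psi_n))/\mu_n\to0$ in $H^{-1}_{\rm loc}$. Hence $Y$ solves the linearization of (11) at $\Psi$, together with (6). This is the elliptic system (23), with analytic coefficients and no source. So $Y$ is analytic.

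**Step 2: $(u,v)=0$.** The functions $f_n=(|u'_n|^2-|u_n|^2)/\mu_n$ are bounded in $W^{1,1}_{\rm loc}$ and converge to $2(u,v)$ in $L^1_{\rm loc}$. On the cell $\mathcal C$ containing $\omega^k_\delta$, the Poincaré inequality gives

$$
\int_{\mathcal C}|f_n|\le\frac{\delta_n^2|\Delta_k|}{\mu_n}+\frac{C\delta_n}{|\omega_n|}\int_{\mathcal C}|\nabla f_n| .
$$

By (H1), some disc $B(z_n,r_0)\subset B(0,D)$ meets only occupied cells. Sum over these cells, using (H2) and the failure of (15). This gives $\int_{B(z_n,r_0)}|f_n|\le C/n$. So $(u,v)$ vanishes in a disc, and hence everywhere by analyticity.

The linearized equations now reduce to (13). Proposition 3 gives $Y=0$, a contradiction. ∎

## 4 Nearby states of low energy differ on a sparse set

From now on we assume (H1)–(H3). The goal of this section is the following result.

**Theorem 3.** *There are $\beta_0\in(0,1]$ and $C$, depending only on $\kappa,H,r_0,D,\delta,|\omega|$ and $I$, with the following property. Let $d,\eta>0$ and $\lambda=d+\sqrt\eta/d$. With high probability, every adapted pair such that*

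$$
\langle|\Phi|^2\rangle\le d^2,\qquad\mathcal E(\Psi)+\mathcal E(\Psi')\le\eta L^2 \tag{16}
$$

*satisfies $\langle|\Phi|\rangle\le Cd\lambda^{\beta_0}$.*

The Cauchy-Schwarz inequality gives $\langle|\Phi|\rangle\le d$, which is the correct order for a small translation of a vortex lattice. We gain the factor $\lambda^{\beta_0}$ as follows.

- (Section 4.1) We introduce a hierarchy of blocks. A block is called active if $\Phi$ is spread out in it.
- (Section 4.2) In an active block, $\Psi$ can be moved locally towards $\Psi'$, at a small cost and with a visible effect on $\rho(u)$.
- (Section 4.3) By Lemma 3, few points belong to many active blocks.
- (Section 4.4) Hence $\Phi$ concentrates at many scales, and each of them gains a factor $2$.

### 4.1 Blocks

Let $\Lambda$ be a large integer, to be fixed in Section 4.3. Until then, the constants $C,c$ do not depend on $\Lambda$. Let $N$ be the largest integer with $\Lambda^{40N}\le1/\lambda$, and set

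$$
R=\Lambda^{4N},\qquad s=d/R,\qquad\beta_0=\frac{\ln2}{40\ln\Lambda}.
$$

Then

$$
d\le R^{-10},\qquad\eta\le R^{-20}d^2,\qquad2^{-N}\le2\lambda^{\beta_0}. \tag{17}
$$

We may assume that $N$ is large, depending on $\Lambda$, since otherwise the trivial bound suffices. We also take $L$ large, depending on $R$.

Place $n=\lfloor L/R\rfloor^2$ disjoint squares of side $R$ in $\mathbb T_L$, along the integer grid. These are the *top blocks*, and they have level $4N$. For $2N<j\le4N$, a block of level $j$ has side $\Lambda^j$ and is divided into $\Lambda^2$ *children* of level $j-1$. All blocks have side at least $\sqrt R$.

A top block is *tame* if the concentric disc $\mathcal B$ of radius $2R$ satisfies

$$
\|\Phi\|^2_{L^2(\mathcal B)}\le R^3d^2,\qquad\mathcal E(\mathcal B)\le R^3\eta . \tag{18}
$$

These discs split into a bounded number of disjoint families. By (5) and (16), the top blocks which are not tame have total area at most $CL^2/R$.

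A block $Q$ of level $j>2N$ is *spread* if the average of $\mu(Q')$ over its children $Q'$ is at least $\mu(Q)/2$. This average never exceeds $\mu(Q)$. We call $Q$ *active* if it is spread, lies in a tame top block, and has $\mu(Q)\ge s$.

Let $Q'$ be a child with center $z$ and side $r$. We denote by $\hat Q'$ the closed disc of center $z$ and radius $\sqrt\Lambda\,r$. Let $\zeta_{Q'}$ be the continuous function which equals $1$ in $B(z,2r)$, vanishes outside $\hat Q'$, and is affine in $\ln|x-z|$ in between. Finally, put

$$
K(Q')=\{k\in K:\omega_\delta^k\subset B(z,2r)\}.
$$

This set is nonempty by (H1), and it has at most $Cr^2/\delta^2$ elements.

### 4.2 Cheap modifications in an active block

**Lemma 4.** *There are $C_1\ge1$ and $c_1>0$, independent of $\Lambda$, such that the following holds for large $\Lambda$ and $N$. Let $Q$ be active, let $Q^*$ be one of its children, and put $t=s/\mu(Q)$. Then at least $\Lambda^2/32$ children $Q'$ of $Q$ have these properties: $\hat Q'\subset\operatorname{int}Q\setminus\overline{Q^*}$, the configuration $\tilde\Psi=\Psi+t\zeta_{Q'}\Phi$ is admissible, and*

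$$
G(\tilde\Psi)-G(\Psi)\le\frac{C_1s^2}{\ln\Lambda}, \tag{19}
$$

$$
\frac1{|K(Q')|}\sum_{k\in K(Q')}\big(\rho_k(\tilde u)-\rho_k(u)\big)^2\ge c_1^2s^2 . \tag{20}
$$

*Proof.* Since $t\le1$, $\tilde u$ is pointwise a convex combination of $u$ and $u'$. So $\tilde\Psi$ is admissible.

**Step 1: Choice of the children.** Let $f$ be the proportion of children with $\mu(Q')\ge\mu(Q)/4$. The average of $\mu(Q')^2$ is $\mu(Q)^2$, and $Q$ is spread. Hence $\frac12\le\frac14+\sqrt f$, that is, $f\ge1/16$.

The condition on $\hat Q'$ excludes a proportion at most $C/\sqrt\Lambda$. Next, $\sum_{Q'}|\nabla\zeta_{Q'}|^2\le C/(r^2\ln\Lambda)$ pointwise, while $\int_Q|\Phi|^2=\Lambda^2r^2\mu(Q)^2$. By Markov's inequality,

$$
\int_Q|\nabla\zeta_{Q'}|^2|\Phi|^2\le\frac{C_1\mu(Q)^2}{\ln\Lambda}
$$

for all but a proportion $1/100$ of the children, with an absolute constant $C_1$. Thus at least $\Lambda^2/32$ children satisfy all three conditions. Let $Q'$ be one of them, and set $\chi=t\zeta_{Q'}$.

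**Step 2: Proof of (19).** The second variation of $G$ at $\Psi$, in a direction $(v,\alpha)$, is

$$
\int|\nabla_Av-i\alpha u|^2+(\operatorname{curl}\alpha)^2-2\alpha\cdot(iv,\nabla_Au)-\kappa^2(a^2-|u|^2)|v|^2+2\kappa^2(u,v)^2 .
$$

Therefore

$$
G''(\Psi)[\chi\Phi,\chi\Phi]=G''(\Psi)[\Phi,\chi^2\Phi]+\int|\nabla\chi|^2|v|^2+(\nabla\chi\times\alpha)^2 .
$$

By Step 1, the last integral is at most $C_1s^2/\ln\Lambda$.

Cover $Q$ by at most $CR^2$ discs $B(y,1)$. By (17), (18) and Lemma 2, each of them carries a gauge in which

$$
\|\Psi\|_{H^1}\le C,\qquad\|\Phi\|_{H^1}\le CR^{3/2}d\le1,\qquad\|G'(\Psi)\|_{H^{-1}}+\|G'(\Psi')\|_{H^{-1}}\le CR^{3/2}\sqrt\eta .
$$

The energy density is a polynomial of degree four in $(\Psi,\nabla\Psi)$, and each term of its Taylor expansion is gauge invariant. Using $|\nabla\chi|\le1$ and the Sobolev inequality in each disc, we get

$$
G(\Psi+\chi\Phi)-G(\Psi)=G'(\Psi)[\chi\Phi]+\tfrac12G''(\Psi)[\chi\Phi,\chi\Phi]+O(R^{13/2}d^3),
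$$

$$
G''(\Psi)[\Phi,\chi^2\Phi]=G'(\Psi')[\chi^2\Phi]-G'(\Psi)[\chi^2\Phi]+O(R^{13/2}d^3).
$$

A partition of unity shows that each of the three terms involving $G'$ is $O(R^5d\sqrt\eta)$. By (17), all the errors are $O(s^2/R)$. This proves (19) for large $N$.

**Step 3: Proof of (20).** Let $x\in Q'$ be a site with $\mu(x)\ge d/R^2$. If $x$ does not satisfy (14), move to a site $z$ which violates that inequality, and repeat. After a walk of total length $l$, the value of $\mu$ has grown by a factor at least $\exp(l/R_0)$. Each step has length at most $R_0$, and $\mu\le R^{3/2}d$ on the unit squares contained in $\mathcal B$. Hence the walk stops within distance $4R_0\ln R$ of $x$. It stops at a site $y$ which satisfies (14) and

$$
\mu(x)\le\exp(-|x-y|/R_0)\,\mu(y).
$$

Since $d/R^2\le\mu(y)\le R^{3/2}d$, the other assumptions of Proposition 4 follow from (17) and (18). By (15) and the Cauchy-Schwarz inequality,

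$$
\mu(y)^2\le C\delta^2\sum_{\omega^k_\delta\subset B(y,R_0)}\Delta_k^2 .
$$

All these $k$ belong to $K(Q')$, because $r\ge\sqrt R$. Summing over the sites of $Q'$ gives

$$
\frac{r^2\mu(Q)^2}{16}\le\sum_{x\in Q'}\mu(x)^2\le\frac{r^2d^2}{R^4}+C\delta^2\sum_{k\in K(Q')}\Delta_k^2 .
$$

As $\mu(Q)\ge d/R$, the root mean square of $\Delta_k$ over $K(Q')$ is at least $c\,\mu(Q)$. Finally, for $k\in K(Q')$,

$$
\rho_k(\tilde u)-\rho_k(u)=t\Delta_k-t(1-t)\rho_k(v),\qquad0\le\rho_k(v)\le CR^3d^2\le CR^{-6}\mu(Q).
$$

Since $t\mu(Q)=s$, (20) follows. ∎

### 4.3 Few points belong to many active blocks

**Lemma 5.** *If $\Lambda$ is large enough, the following holds with high probability. For every adapted pair satisfying (16), the set $X$ of points belonging to at least $N$ active blocks has area at most $4^{-N}L^2$.*

*Proof.* The pair depends on $\xi$, whereas Lemma 3 requires directions which do not. We therefore choose the directions at random.

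**Step 1: Random directions.** An *index* is a pair $i=(\mathcal Q,j)$, where $\mathcal Q$ is a top block and $2N<j\le4N$. Independently of $\xi$, and independently for each $\mathcal Q$, make the following auxiliary choices.

- Choose uniformly a block $Q_{2N}\subset\mathcal Q$ of level $2N$. Let $Q_j$ be the block of level $j$ containing it.
- For each $j>2N$, choose independently and uniformly a child $Q_j'$ of $Q_j$.
- For each $j>2N$, let $\mathbf e_i\in\mathbb R^K$ have independent symmetric entries $\pm|K(Q'_j)|^{-1/2}$ on $K(Q_j')$, and vanish elsewhere.

The index $i$ is *separated* if $\hat Q_j'\subset\operatorname{int}Q_j\setminus\overline{Q_{j-1}}$. Distinct separated indices have disjoint discs $\hat Q'_j$, so their vectors $\mathbf e_i$ have disjoint supports. Set

$$
m=\lfloor4^{-N}n/2\rfloor,\qquad M=mN,\qquad\sigma^2=\frac{2C_1s^2}{w\ln\Lambda},\qquad\ell=\frac{c_1s}2 .
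$$

For large $L$ we have $m\ge4^{-N}n/4\ge L^2/R^3$.

A *pattern* is a set of $M$ indices, consisting of $N$ indices from each of $m$ top blocks. The number of patterns is at most $\binom nm4^{Nm}\le192^M$. Call a pattern *degenerate* if its indices are separated and the event in (9) occurs for its vectors $\mathbf e_i$. Let $\mathcal N$ be the number of degenerate patterns. Applying Lemma 3 conditionally on the auxiliary choices, we get

$$
\mathbb E\,\mathcal N\le\big(C_2/\sqrt{\ln\Lambda}\big)^M, \tag{21}
$$

with $C_2$ independent of $\Lambda$.

**Step 2: A pair with large $X$ produces degenerate patterns.** Fix $\xi$, and suppose that some adapted pair satisfying (16) has $|X|>4^{-N}L^2$. Fix this pair. Call $i=(\mathcal Q,j)$ *successful* if $Q_j$ is active, $Q_j'$ is one of the children given by Lemma 4 with $Q^*=Q_{j-1}$, and the corresponding $\tilde u$ satisfies

$$
|\mathbf e_i\cdot\xi|\le8,\qquad|\mathbf e_i\cdot\rho(u)|\le8,\qquad|\mathbf e_i\cdot\rho(\tilde u)|\le8,\qquad|\mathbf e_i\cdot(\rho(\tilde u)-\rho(u))|\ge\ell .
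$$

A pattern made of successful indices is degenerate. To see this, perform any subset of its $M$ modifications. By (16), (17) and (19), the resulting admissible configuration has excess at most

$$
\eta L^2+\frac{MC_1s^2}{\ln\Lambda}\le wM\sigma^2 .
$$

Here we used $\eta L^2\le R^{-15}Ms^2$. By (8), the vector $(\mathbf e_i\cdot\rho)_i$ of this configuration belongs to $S(\xi)$. Its $i$-th coordinate depends only on whether the $i$-th modification was performed. So the convex set $S(\xi)$ contains the $2^M$ vertices of a box with all sides at least $\ell$, and $|S(\xi)|\ge\ell^M$.

We now estimate the probability of success with respect to the auxiliary choices. Consider the four inequalities above, for a fixed child given by Lemma 4. By (20) and the Paley-Zygmund inequality, the last one holds with probability at least $3/16$. The vectors $\xi$, $\rho(u)$ and $\rho(\tilde u)$ have entries in $[0,1]$. By Chebyshev's inequality, each of the first three fails with probability at most $1/64$. So all four hold with probability at least $1/8$.

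Consequently, given $Q_{2N}$, the indices with $Q_j$ active are successful independently, each with probability at least $1/256$. Put $x_{\mathcal Q}=|X\cap\mathcal Q|/R^2\in[0,1]$. The top block $\mathcal Q$ has at least $N$ successful indices with probability at least $256^{-N}x_{\mathcal Q}$. Moreover $\sum x_{\mathcal Q}\ge4^{-N}n\ge2m$. Summing over the sets $\mathcal T$ of $m$ top blocks, we obtain

$$
\mathbb E[\mathcal N\mid\xi]\ge256^{-M}\sum_{\mathcal T}\prod_{\mathcal Q\in\mathcal T}x_{\mathcal Q}\ge256^{-M}\,\frac{2m(2m-1)\cdots(m+1)}{m!}\ge256^{-M}.
$$

**Step 3: Conclusion.** By (21) and Markov's inequality, the event $\mathbb E[\mathcal N\mid\xi]\ge256^{-M}$ has probability at most $(256\,C_2/\sqrt{\ln\Lambda})^M$. We fix $\Lambda$ so large that this is at most $2^{-M}$. Since $M\ge L^2/R^3$, the lemma follows. ∎

### 4.4 Proof of Theorem 3

Assume the conclusion of Lemma 5, and let $\Omega$ be the union of the top blocks. For $x\in\Omega$, let $\mu_j(x)$ be the value of $\mu$ on the block of level $j$ containing $x$. Let $\nu_j(x)$ be the number of blocks of level greater than $j$ which contain $x$ and are not spread. By the definition of a spread block,

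$$
\int_\Omega2^{\nu_{j-1}}\mu_{j-1}\le\int_\Omega2^{\nu_j}\mu_j\qquad(2N<j\le4N).
$$

Thus $\int_\Omega2^{\nu_{2N}}\mu_{2N}\le\int_\Omega\mu_{4N}\le dL^2$. We also have $\int_\Omega|\Phi|\le\int_\Omega\mu_{2N}$ and $\int_\Omega\mu_{2N}^2\le d^2L^2$.

The following four sets cover $\Omega$. We bound $L^{-2}\int\mu_{2N}$ on each of them.

- On $\{\nu_{2N}\ge N\}$, the bound is $2^{-N}d$.
- On the union of the blocks with $\mu(Q)<s$, the bound is $s$. This follows by summing over the maximal such blocks.
- On the union of the top blocks which are not tame, the Cauchy-Schwarz inequality gives $Cd/\sqrt R$.
- On $X$, the Cauchy-Schwarz inequality and Lemma 5 give $2^{-N}d$.

Finally, $\mathbb T_L\setminus\Omega$ has area at most $2RL$, and contributes at most $d\sqrt{2R/L}$ to $\langle|\Phi|\rangle$. For large $L$ we conclude that $\langle|\Phi|\rangle\le C2^{-N}d\le Cd\lambda^{\beta_0}$. ∎

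## 5 Proofs of Theorems 1 and 2

Both theorems follow from one estimate on paths. The parameter of the path is the time in Theorem 1, and the height in Theorem 2. We set $\beta=\beta_0/16$.

### 5.1 Paths of low energy transport little flux

**Proposition 5.** *Let $\bar\eta,\theta>0$. With high probability, the following holds for all $T,V>0$ such that $\bar\eta+\bar\eta/(VT)^2\le\theta$. Every path with*

$$
\frac1T\int_0^T\mathcal E(\Psi_t)\,dt\le\bar\eta L^2,\qquad\frac1T\int_0^T\langle|\partial_t\Psi|^2\rangle\,dt\le V^2
$$

*satisfies $|\langle A_T-A_0\rangle|\le C\theta^\beta VT$.*

*Proof.* Let $P(t)=\langle A_t-A_0\rangle$. Then $|P(t)-P(t')|\le V\sqrt{T|t-t'|}$, so we may assume $\theta<1$. Put

$$
d=\bar\eta^{1/2}\theta^{-1/4},\qquad\eta=\bar\eta\,\theta^{-1/4},\qquad\tau=\theta^\beta d/V .
$$

Then $\lambda=d+\sqrt\eta/d\le2\theta^{1/8}$ and $\tau\le\theta^{1/4}T$. Assume the conclusion of Theorem 3 for these $d$ and $\eta$. Any two admissible configurations on the same bundle then satisfy

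$$
|\langle A'-A\rangle|\le Cd\,\theta^{2\beta}+\frac{\langle|\Psi'-\Psi|^2\rangle}d+d\,\frac{\mathcal E(\Psi)+\mathcal E(\Psi')}{\eta L^2}.
$$

Indeed, if (16) holds, we use Lemma 1 and Theorem 3. If it fails, the Cauchy-Schwarz inequality bounds the left side by one of the last two terms.

Apply this to $\Psi_t$ and $\Psi_{t+\tau}$, and integrate:

$$
\frac1T\int_0^{T-\tau}|P(t+\tau)-P(t)|\,dt\le Cd\,\theta^{2\beta}+\frac{\tau^2V^2}d+2d\,\theta^{1/4}\le C\theta^\beta\tau V .
$$

On the other hand,

$$
\frac1\tau\int_0^{T-\tau}\big(P(t+\tau)-P(t)\big)dt=\frac1\tau\int_{T-\tau}^TP-\frac1\tau\int_0^\tau P .
$$

The right side differs from $P(T)$ by at most $2V\sqrt{T\tau}\le2\theta^{1/8}VT$. The result follows. ∎

### 5.2 Proof of Theorem 1

Inserting $J\cdot E\le\frac12|J|^2+\frac12|E|^2$ in (3), we obtain

$$
\frac{\mathcal E(\Psi_t)}{L^2}+\frac12\int_0^t\langle|\partial_t\Psi|^2\rangle\le2|J|^2T\qquad(0\le t\le T).
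$$

Apply Proposition 5 with $\bar\eta=2|J|^2T$, $V=2|J|$ and $\theta=2(|J|^2T+1/T)$. Since $T\overline E=-\langle A_T-A_0\rangle$, this gives (4). ∎

### 5.3 Proof of Theorem 2

A minimizer of $G^{3D}$ has $|u|\le1$, by truncation. Cut the sample at $x_3=0$, and choose the gauge $A_3=0$ on $\mathbb T_L\times[0,T]$. The horizontal slices form a path $\Psi_t$, with $t=x_3$. The horizontal part of the induction is $h_\perp=(\partial_tA)^\perp$, and

$$
G^{3D}=\int_0^T\Big\{G(\Psi_t)+L^2\Big\langle\tfrac12|\partial_t\Psi|^2-H_\perp\cdot h_\perp+\tfrac12|H_\perp|^2\Big\rangle\Big\}dt .
$$

Compare with a minimizer of $G$, extended independently of $x_3$. Since $H_\perp\cdot h_\perp\le|H_\perp|^2+\frac14|\partial_t\Psi|^2$, we find

$$
\frac1T\int_0^T\Big\{\frac{\mathcal E(\Psi_t)}{L^2}+\frac14\langle|\partial_t\Psi|^2\rangle\Big\}dt\le|H_\perp|^2 .
$$

Apply Proposition 5 with $\bar\eta=|H_\perp|^2$, $V=2|H_\perp|$ and $\theta=2|H_\perp|^2$. These values are allowed for all $T\ge1/|H_\perp|$. Since $T|\overline h_\perp|=|\langle A_T-A_0\rangle|$, the theorem follows. ∎

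### 5.4 Comparison with the homogeneous sample

The following elementary bounds justify Remark 1. The first expresses the flux flow of [3].

**Proposition 6.** *Let $\kappa/\sqrt2<H<\kappa^2$. There is $c>0$ such that, for large $L$ and any $0\le a\le1$, minimizers of $G$ satisfy $\langle h\rangle\ge c$. If moreover $a\equiv1$, then:*

1. *every smooth solution of (2) starting from a minimizer has $|\overline E|\ge c|J|$ for $T\le|J|^{-2}$;*
2. *minimizers of $G^{3D}$ have $|\overline h_\perp|\ge c|H_\perp|$ once $T$ is large enough, depending on $L$ and $H_\perp$.*

*Proof.* A configuration with $u=0$ shows that $\min G\le\kappa^2L^2/4+o(1)$. By Jensen's inequality, $b:=\langle h\rangle\ge H-\kappa/\sqrt2-o(1)$.

For 1, let $\nu$ be a unit vector and $W=(\nu\cdot\nabla_Au,\ h\nu^\perp)$. This is an infinitesimal translation combined with a gauge transformation, so $G'(\Psi)[W]=0$. Pairing (2) with $W$ gives $\langle\partial_t\Psi\cdot W\rangle=-b\,J\cdot\nu^\perp$. By (3), $\langle|W|^2\rangle\le C$. Hence $\langle|\partial_t\Psi|^2\rangle\ge c|J|^2$. Since $\Psi_0$ is a minimizer, (3) then gives $J\cdot\overline E\ge c|J|^2$.

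For 2, pull back a minimizer of $G$ by the map $(x,x_3)\mapsto x-x_3\vartheta$, where $\vartheta\in(L/T)\mathbb Z^2$. Compared with $\vartheta=0$, the energy per unit volume changes by at most $C|\vartheta|^2-b\,H_\perp\cdot\vartheta$. For large $T$, this can be made smaller than $-c|H_\perp|^2$. The formula for $G^{3D}$ in Section 5.3 then gives $H_\perp\cdot\overline h_\perp\ge c|H_\perp|^2$ for every minimizer. ∎

## A Proof of Lemma 2

*Assertion 1.* Let $g(r)$ be the energy of $\Psi$ in $B(y,r)$, and let $3\le r<r'\le4$. Take a cut-off function $\zeta$ compactly supported in $B(y,r')$, equal to $1$ in $B(y,r)$, with $|\nabla\zeta|\le2/(r'-r)$. Replace $u$ by $(1-\zeta)u$. Then use (R) to replace $h$ in $B(y,r)$ by a constant within $1$ of $H$. This comparison gives

$$
g(r')\le1+2\big(g(r')-g(r)\big)+C(r'-r)^{-2},
$$

that is, $g(r)\le\frac12g(r')+C(r'-r)^{-2}$. A bounded nonnegative function satisfying this for all $3\le r<r'\le4$ has $g(3)\le C'$, where $C'$ depends only on $C$ [13, Ch. V, Lemma 3.1].

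For (7), take $A=\nabla^\perp\phi$, where $\Delta\phi=h$ in $B(y,3)$ and $\phi=0$ on its boundary.

*Assertion 2.* Let $W$ be smooth and compactly supported in $B(y,2)$, with $\|W\|_{H^1}\le1$. By the Sobolev inequality, for $|t|\le1$,

$$
-\mathcal E(\Psi,B(y,4))\le G(\Psi+tW)-G(\Psi)\le t\,G'(\Psi)[W]+Ct^2 .
$$

Optimize in $t$. This argument uses only a bound on $\|\Psi\|_{H^1(B(y,2))}$.

*Assertion 3.* By assertion 1 and (6), the field $\alpha$, its curl and its divergence are bounded in $L^2(B(y,3))$. So $\Psi'$ is bounded in $H^1(B(y,2))$, and the previous argument applies to $\Psi'$.

The two components of $G'(\Psi)$ are

$$
\begin{aligned}
&-\Delta u+2iA\cdot\nabla u+i(\operatorname{div}A)u+|A|^2u-\kappa^2(a^2-|u|^2)u,\\
&-\Delta A+\nabla\operatorname{div}A-(iu,\nabla u)+|u|^2A .
\end{aligned} \tag{22}
$$

Since $\operatorname{div}A=0$ and $\operatorname{div}A'=(iu,v)$, those of $G'(\Psi')-G'(\Psi)$ are

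$$
\begin{aligned}
&-\Delta v+2iA'\cdot\nabla v+2i\alpha\cdot\nabla u+i(iu,v)u'+|A'|^2v+\big((A+A')\cdot\alpha\big)u\\
&\qquad-\kappa^2(a^2-|u'|^2)v+\kappa^2(u+u',v)u,\\[2pt]
&-\Delta\alpha+\nabla(iu,v)-(iu',\nabla v)-(iv,\nabla u)+|u'|^2\alpha+(u+u',v)A .
\end{aligned}
$$

Thus, in $B(y,2)$,

$$
-\Delta\Phi=P_1\nabla\Phi+P_0\Phi+f,\qquad\|P_1\|_{L^4}+\|P_0\|_{L^2}\le C,\qquad\|f\|_{H^{-1}}\le C\mathcal E_y^{1/2}. \tag{23}
$$

Let $\zeta\in C_c^\infty(B(y,2))$ equal $1$ in $B(y,1)$. Testing (23) with $\zeta^2\Phi$ gives

$$
\|\zeta\Phi\|_{H^1}^2\le C\Big(\|\Phi\|_{L^2}^2+\|\zeta\Phi\|_{L^4}^2+\|\zeta\Phi\|_{H^1}\big(\|\zeta\Phi\|_{L^4}+\mathcal E_y^{1/2}\big)\Big).
$$

We conclude with the inequality $\|\zeta\Phi\|_{L^4}^2\le C\|\zeta\Phi\|_{L^2}\|\zeta\Phi\|_{H^1}$ and Young's inequality. ∎

## B Proof of Lemma 3

The first step is an approximate form of Minty's parametrization of a monotone graph [17]. Write $\xi=\xi^\circ+\sum t_i\mathbf e_i$, with $\xi^\circ$ orthogonal to all the $\mathbf e_i$. For fixed $\xi^\circ$, consider the closed set

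$$
\Gamma=\Big\{(t,y)\in[-8,8]^{2M}:\ y\in S\Big(\xi^\circ+\sum t_i\mathbf e_i\Big)\Big\}.
$$

If $(t,y)$ and $(t',y')$ belong to $\Gamma$, adding their defining inequalities gives

$$
(t-t')\cdot(y-y')\le2M\sigma^2 .
$$

So, for each $z$, the set $\{t:(t,t-z)\in\Gamma\}$ has diameter at most $\sigma\sqrt{2M}$. It is empty unless $z\in[-16,16]^M$. A ball of radius $\sigma\sqrt{2M}$ in $\mathbb R^M$ has volume at most $(6\sigma)^M$. Hence $|\Gamma|\le(192\sigma)^M$.

Let $\mathbf p(\xi)=\prod_kp(\xi_k)$. By Markov's inequality, the probability in (9) is at most

$$
(192\sigma/\ell)^M\int\sup_t\,\mathbf p\Big(\xi^\circ+\sum t_i\mathbf e_i\Big)\,d\xi^\circ .
$$

The supports of the $\mathbf e_i$ are disjoint, so this integral is a product of $M$ factors. Let $\mathbf p_i$ be the joint density of the contrasts in the support of $\mathbf e_i$. The $i$-th factor is

$$
\int_{\mathbf e_i^\perp}\sup_{t\in\mathbb R}\mathbf p_i(x+t\mathbf e_i)\,dx\le\int|\mathbf e_i\cdot\nabla\mathbf p_i|=\mathbb E\,\Big|\sum_k(\mathbf e_i)_k\frac{p'}{p}(\xi_k)\Big|\le\sqrt I .
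$$

The last inequality holds because the variables $(p'/p)(\xi_k)$ are independent and centered, with variance $I$. This proves (9). ∎
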